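\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newcommand{\T}{\mathcal T}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\p}{\partial}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\tr}{\operatorname{tr}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Reciprocal energy and holomorphic retracts]{Reciprocal energy functions and holomorphic retracts of Teichm\"uller space}
\author{Claude}
\date{Autonomous unpublished manuscript}

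\begin{abstract}
We determine all holomorphic retracts of dimension at least two of the Teichm\"uller space $\T_{g,n}$. Apart from the whole space, the only ones are the Weierstrass sections over $\T_{2,0}$ and $\T_{1,2}$. It follows that for $g\geq 3$ a holomorphic self-map fixing three points which do not lie on one Teichm\"uller disk is an automorphism, and that the embedding defined by a nontrivial covering of closed surfaces has no holomorphic left inverse. We also classify the holomorphic isometric submersions onto Teichm\"uller spaces of dimension at least two, low genus included. The proof takes the second variation of energy along the fibers of a retraction. Following Kim, Wan and Zhang, we then show that a negative power of an energy function is superharmonic on a pencil of quadratic differentials, and hence constant.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

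The complex geometry of the Teichm\"uller space $\T_{g,n}$ is governed by its Kobayashi metric. This metric equals the Teichm\"uller metric \cite{Royden}. In dimension at least two it forces automorphisms to come from mapping classes, up to a few coincidences in low genus \cite{Royden, EK1}, and it differs from the Carath\'eodory metric \cite{Markovic, GM}. Energies of harmonic maps give plurisubharmonic functions on Teichm\"uller space \cite{Toledo}, and Kim, Wan and Zhang \cite{KWZ} proved that their reciprocals are plurisuperharmonic. We use the mechanism behind this last theorem to classify the holomorphic retracts of $\T_{g,n}$ of dimension at least two.

A \emph{holomorphic retract} is the image $Y$ of a holomorphic map $R:\T_{g,n}\to\T_{g,n}$ with $R\circ R=R$. It is a closed connected complex submanifold \cite{Cartan}. Two kinds of retracts have been studied. The first kind has dimension one, and is then a Teichm\"uller disk. Kra \cite{Kra} showed that disks whose differentials have only even zeros are retracts, and Markovi\'c \cite{Markovic} found disks which are not; for later progress see \cite{GM, AW, LinSu, AANZ}. The second kind consists of holomorphic sections of forgetful maps, which were classified by Hubbard \cite{Hubbard} and by Earle and Kra \cite{EK1, EK2}. A surface of genus two has an involution with six fixed points. A torus with two marked points has an involution which exchanges them and has four fixed points. Marking some of these fixed points gives sections of $\T_{2,n}\to\T_{2,0}$ and of $\T_{1,n}\to\T_{1,2}$, which we call \emph{Weierstrass sections}.

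There are many other candidates. Retracts are totally geodesic, and totally geodesic submanifolds of higher dimension arise from branched coverings, from finite groups of mapping classes, and from the exceptional constructions of \cite{MMW, EMMW}; see \cite{Wright, BS, Jia} for their structure. In a bounded convex domain every nonempty fixed point set of a holomorphic self-map is a retract \cite{Vigue}. This raises the problem of deciding which submanifolds of Teichm\"uller space are retracts when nothing is assumed about the retraction. To our knowledge it was open in every dimension greater than one, even for the hyperelliptic locus in $\T_{3,0}$. We solve it for all $g$ and $n$.

\begin{thm}\label{main}
Let $Y\neq\T_{g,n}$ be a holomorphic retract of $\T_{g,n}$ with $\dim Y\geq2$. Then either $g=2$, $1\leq n\leq6$ and $Y$ is the image of a Weierstrass section over $\T_{2,0}$, or $g=1$, $3\leq n\leq 6$ and $Y$ is the image of a Weierstrass section over $\T_{1,2}$. Conversely, all these images are holomorphic retracts.
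\end{thm}

Thus for $g=0$ or $g\geq3$ a proper retract is a point or a Teichm\"uller disk. Here are two consequences.

\begin{cor}\label{cover}
Let $\widetilde S\to S$ be a covering of degree at least two between closed surfaces of genus at least two. Then the induced embedding $\T(S)\to\T(\widetilde S)$ has no holomorphic left inverse.
\end{cor}

\begin{cor}\label{iterate}
Let $g=0$ or $g\geq 3$, and let $F$ be a holomorphic self-map of $\T_{g,n}$ which is not an automorphism. Then the fixed point set of $F$ is empty, a point, or a Teichm\"uller disk. At a fixed point, $dF$ has at most one eigenvalue of modulus one, counted with multiplicity.
\end{cor}

The same argument applies to maps between different Teichm\"uller spaces. A holomorphic map $F$ is an \emph{isometric submersion at $X$} if $dF_X$ sends the unit ball onto the unit ball. The classification of isometric submersions is one of the two questions of \cite{Gekhtman}. Gekhtman and Greenfield \cite{GG} proved that they are forgetful maps, with possible exceptions in low genus. By a \emph{standard projection} we mean a forgetful map $\T_{g,n}\to\T_{g,l}$ with $3g-3+l\geq2$, the identity included, or a composition
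\[
\T_{2,n}\to\T_{2,0}\cong\T_{0,6}\to\T_{0,5}.
\]

\begin{thm}\label{subm}
Let $F:\T_{g,n}\to\T'$ be a holomorphic map to a Teichm\"uller space of dimension at least two.
\begin{itemize}
\item[(i)] If $F$ is an isometric submersion at one point $X$, then $\ker dF_X=\ker d\pi_X$ for a standard projection $\pi$. If moreover $n=0$ and $g\geq3$, then $F$ is biholomorphic.
\item[(ii)] If $F$ is an isometric submersion at every point, then $F$ is a standard projection followed by a biholomorphism.
\end{itemize}
\end{thm}

The method of Royden, Hubbard and Earle--Kra studies the norm on a single cotangent space. The coderivative of a retraction is a projection of norm one there, and they show that no such projection exists. This cannot prove Corollary \ref{cover}, because averaging over the sheets of a covering is such a projection. Our obstruction is of second order.

We now describe it. The norm $\|q\|=\int_X|q|$ of a quadratic differential is, up to normalization, the energy of a harmonic map to the tree dual to its horizontal foliation \cite{Wolf}. As in \cite{KWZ}, we write this energy as an integral along the fibers of a family of curves and differentiate twice. Fix $X\in Y$ and $q$ in the image $Q$ of $dR_X^*$, and pull $q$ back to the points of $R^{-1}(X)$. By the Schwarz lemma the energy is largest at $X$. In a direction $[\mu]\in\ker dR_X$ the second variation then gives
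\begin{equation}\label{intro-ineq}
\int_X\frac{|\dot q|^2}{4|q|}\leq\int_X|\mu|^2|q|.
\end{equation}
The point is that $\dot q$ depends \emph{linearly} on $q$. When $q$ moves in a pencil in $Q$, the inequality produces a negative semidefinite holomorphic subbundle in the cohomology of the double covers on which $\sqrt q$ is defined. The Hodge bundle is a positive one. We compare them by the following statement.

\begin{thm}\label{super}
Let $U$ be the complement of a finite set in $\PP^1$. Let $H$ be a flat bundle on $U$ with a flat Hermitian form of signature $(r,r)$, $r\geq1$, whose monodromy at each puncture has all eigenvalues of modulus one. Let $A,\Lambda\subset H$ be holomorphic subbundles of rank $r$, with $A$ positive definite and $\Lambda$ negative semidefinite. Then the energy function $E(A,\Lambda)$ defined in \eqref{energy} has the property that $E^{-1/(2r)}$ is superharmonic, and $A$ is a flat subbundle.
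\end{thm}

This is a relative of the theorem of the fixed part \cite{Schmid}. Its proof is the argument of \cite{KWZ}: the Cauchy--Schwarz inequality bounds the first variation by the second. Passing to a negative power matters, since a positive superharmonic function on $U$ is constant whatever its behavior at the punctures. Flatness of $A$ contradicts the way in which the zeros of the pencil collide, unless $Q$ is the cotangent space of a standard projection. No classification of totally geodesic submanifolds is used.

\begin{rem}
Theorem \ref{main} shows in particular that the following are not retracts.
\begin{itemize}
\item[(i)] The fixed locus of a nontrivial finite group of mapping classes in $\T_{g,0}$, $g\geq3$, when it has dimension at least two.
\item[(ii)] The totally geodesic surfaces of \cite{MMW, EMMW}.
\end{itemize}
The proof needs a pencil, so it does not decide which Teichm\"uller disks are retracts.
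\end{rem}

Section \ref{s1} collects facts on Teichm\"uller disks and on linear systems of quadratic differentials. Section \ref{s2} contains the two variations of energy and the proof of Theorem \ref{super}. In Section \ref{s3} we study the energy along a pencil and identify the space $Q$. Theorem \ref{main} and its corollaries are proved in Section \ref{s4}, and Theorem \ref{subm} in Section \ref{s5}.

\section{Preliminaries}\label{s1}

\subsection{Teichm\"uller disks and standard projections}
Write $\T=\T_{g,n}$. We regard $X\in\T$ as a compact Riemann surface with $n$ marked points. The cotangent space $Q(X)$ consists of the meromorphic quadratic differentials whose poles are simple and lie at marked points. A tangent vector $v=[\mu]$ pairs with it by $q(v)=\int_X\mu q$, and carries the norm dual to $\|q\|$. We use the following classical facts.
\begin{itemize}
\item[(T1)] The derivative of a holomorphic map between Teichm\"uller spaces has norm at most one \cite{Royden}.
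\item[(T2)] For $q\neq0$, the vector $v_q=[\bar q/|q|]$ is the only unit vector with $q(v_q)=\|q\|$, and it determines $q$ up to a positive factor. Let $\tau_q(s)$, $|s|<1$, be the Teichm\"uller disk given by the Beltrami differentials $s\bar q/|q|$. Then $q\mapsto\tau_q(\|q\|)$, with $0\mapsto X$, is a bijection from the open unit ball of $Q(X)$ onto $\T$.
\item[(T3)] A holomorphic map from the unit disk to $\T$ which preserves the length of one nonzero vector, or the distance between two distinct points, is a Teichm\"uller disk \cite{Royden, EKK}.
\end{itemize}

\begin{lemma}\label{disks}
Let $F$ be a holomorphic map between Teichm\"uller spaces. If $q=dF_X^*\xi$ and $\|q\|=\|\xi\|\neq0$, then $F\circ\tau_q=\tau_\xi$.
\end{lemma}

\begin{proof}
We have $\xi(dF(v_q))=\|\xi\|$ and $\|dF(v_q)\|\leq1$. So $dF(v_q)=v_\xi$ by (T2), and (T3) applies.
\end{proof}

There are finitely many standard projections on $\T$. Each is an isometric submersion at every point and has connected fibers. Their sections are governed by the following result.

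\begin{thm}[{\cite{Hubbard, EK1, EK2}}]\label{sections}
If $3g-3+l\geq2$ and the forgetful map $\T_{g,l+1}\to\T_{g,l}$ has a holomorphic section, then $(g,l)$ is $(2,0)$ or $(1,2)$, and the section is a Weierstrass section.
\end{thm}

Retractions and isometric submersions share the following property.

\begin{defn}
A holomorphic map $F:\T\to\T'$ between Teichm\"uller spaces is \emph{tight at $X$} if it has constant rank near $X$ and there is a linear map $q\mapsto\xi_q$ from $\im dF_X^*$ to $Q(F(X))$ with $dF_X^*\xi_q=q$ and $\|\xi_q\|=\|q\|$.
\end{defn}

\subsection{Linear systems and double covers}\label{s12}
Let $Q\subset Q(X)$ be a subspace of dimension $d\geq2$. Put
\[
k(x)=\min_{q\in Q}\ord_xq\geq-1,\qquad m=4g-4-\sum_{x\in X}k(x),
\]
and let $n_o$ be the number of points where $k$ is odd. For $q\in Q\setminus 0$ we call $\operatorname{div}q-\sum k(x)x$ the divisor of \emph{moving zeros}; it has degree $m\geq1$. Let $Q^\circ$ be the set of $q$ whose moving zeros are simple and avoid the marked points and the support of $k$. By Bertini's theorem it is a nonempty Zariski open subset of $Q$.

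For $q\in Q^\circ$ let $\widehat X_q\to X$ be the double cover on which $q$ has a square root $\omega_q$. It is connected and has $m+n_o$ branch points. The anti-invariant parts of $H^1(\widehat X_q,\C)$ form a flat bundle $\mathcal H$ over $Q^\circ$, with the flat Hermitian form
\[
\langle\alpha,\beta\rangle=\frac{\sqrt{-1}}4\int_{\widehat X_q}\alpha\wedge\bar\beta .
\]
The anti-invariant holomorphic forms are the forms $\eta_\phi=\phi/\omega_q$, where $\phi$ runs through the space
\[
V=\{\phi\in Q(X):\ \ord_x\phi>k(x)/2-1\text{ for all }x\}.
\]
This space contains $Q$ and does not depend on $q$. We have $\mathcal H=\eta(V)\oplus\overline{\eta(V)}$ and
\begin{equation}\label{hodge}
\langle\eta_\phi,\eta_\psi\rangle=\int_X\frac{\phi\bar\psi}{|q|},\qquad \dim V=g-1+\frac{m+n_o}2 .
\end{equation}
The classes of $\omega_q$ and $\eta_\phi$ are holomorphic sections of $\mathcal H$, as one sees from their periods. The derivative of $\omega_q$ in a direction $\psi\in Q$ is $\frac12\eta_\psi$.

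\begin{lemma}\label{polar}
Let $\sigma$ be a holomorphic section of $\mathcal H$ with $\langle\sigma,\omega_q\rangle=0$ for all $q\in Q^\circ$. Then $\langle\sigma,\eta_\psi\rangle=0$ for all $\psi\in Q$.
\end{lemma}

\begin{proof}
Take the antiholomorphic derivative in the direction $\psi$.
\end{proof}

A \emph{pencil} is a pair $\psi_0\in Q^\circ$, $\psi_1\in Q$ with $\min(\ord_x\psi_0,\ord_x\psi_1)=k(x)$ for all $x$. The map $f=\psi_1/\psi_0:X\to\PP^1$ then has degree $m$. We denote its local degree at $x$ by $e(x)$. If $d=2$, then $e$ does not depend on the pencil.

\begin{defn}\label{split}
The space $Q$ is \emph{split} if the following conditions hold.
\begin{itemize}
\item[(S1)] $V=Q\oplus W$, where $\int_X\phi\,\bar q/|q|=0$ for all $\phi\in W$ and $q\in Q\setminus0$.
\item[(S2)] $\mathcal H_Q=\eta(Q)\oplus\overline{\eta(Q)}$ is a flat subbundle of $\mathcal H$.
\item[(S3)] If $d=2$, then $e(x)$ divides $k(x)+2$ for every $x\in X$.
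\end{itemize}
\end{defn}

Suppose that $Q$ is split and put $r=\dim W$. By (S1) and Lemma \ref{polar}, the orthogonal complement of $\mathcal H_Q$ is
\[
\mathcal H_W=\eta(W)\oplus\overline{\eta(W)}.
\]
By (S2) it is flat, and it has signature $(r,r)$.

\section{Variations of energy along the fibers}\label{s2}

In the first two subsections $F:\T\to\T'$ is tight at $X$, and we write $Q=\im dF_X^*$ and $N=\ker dF_X$.

\subsection{The first variation}
Choose smooth Beltrami differentials which vanish near the marked points and represent a basis of $T_X\T$. Their small linear combinations give a holomorphic chart at $X$. The fiber of $F$ through $X$ is a submanifold near $X$; parametrize it holomorphically by a neighborhood of $0$ in $N$, with derivative the identity. For $v\in N$, the line $\C v$ gives a curve $X_s$ in the fiber, with Beltrami differentials $\mu_s=s\mu+O(s^2)$. Here $[\mu]=v$, and $\mu$ is linear in $v$.

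For $q\in Q\setminus0$ put $q(s)=dF_{X_s}^*\xi_q\in Q(X_s)$. In a local coordinate $z$ of $X$,
\[
q(s)=\varphi_s\,(dz+\mu_s\,d\bar z)^2,\qquad \varphi_s\,dz^2=q+s\dot q+O(s^2).
\]
The function $\varphi_s$ is holomorphic in $s$, both pointwise and in $L^1$, and it is smooth away from the marked points. The differential $\dot q$ is linear in $v$ and linear in $q$. The energy is the fiber integral
\begin{equation}\label{fiber}
\|q(s)\|=\int_X|\varphi_s|\,(1-|\mu_s|^2).
\end{equation}
By (T1) and tightness,
\begin{equation}\label{max}
\|q(s)\|\leq\|\xi_q\|=\|q\|.
\end{equation}

\begin{lemma}\label{first}
We have $\int_X\dot q\,\bar q/|q|=0$.
\end{lemma}

\begin{proof}
By \eqref{fiber} and dominated convergence,
\[
\|q(s)\|=\|q\|+\operatorname{Re}\Big(s\int_X\dot q\,\frac{\bar q}{|q|}\Big)+o(|s|).
\]
The linear term vanishes by \eqref{max}.
\end{proof}

\subsection{The second variation}

\begin{thm}\label{second}
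The inequality \eqref{intro-ineq} holds for all $v\in N$ and $q\in Q\setminus0$.
\end{thm}

\begin{proof}
Let $M_\rho(z)$ be the mean of $|\varphi_s(z)|$ over the circle $|s|=\rho$. By subharmonicity, $M_\rho\geq|q|$. Where $q$ is finite and nonzero we may write $|\varphi_s|=|\sqrt{\varphi_s}|^2$, and we find
\[
\lim_{\rho\to0}\frac{M_\rho-|q|}{\rho^2}=\frac{|\dot q|^2}{4|q|}.
\]
Averaging \eqref{max} over the circle and using \eqref{fiber} gives
\[
\int_X\frac{M_\rho-|q|}{\rho^2}\leq\int_X|\mu|^2|q|+o(1).
\]
Now apply Fatou's lemma.
\end{proof}

\begin{cor}\label{lambda}
Suppose that $Q$ is split. Then $\mathcal H_W$ has a negative semidefinite holomorphic subbundle of rank $r$.
\end{cor}

\begin{proof}
The forms $\sqrt{\varphi_s}\,(dz+\mu_sd\bar z)$ are local square roots of $q(s)$, so they are closed. Differentiating at $s=0$, we see that for $q\in Q^\circ$ the anti-invariant form
\[
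\sigma_v=\frac{\dot q}{2\omega_q}+\mu\,\omega_q
\]
on $\widehat X_q$ is closed away from a finite set. It is square integrable by Theorem \ref{second}. Points have zero capacity, so $\sigma_v$ is closed as a current and defines a class in $\mathcal H$. Its periods along loops avoiding the finite set are holomorphic in $q$, because $\dot q$ is linear in $q$. Separating types, we get
\begin{equation}\label{pairings}
\langle\sigma_v,\sigma_v\rangle=\int_X\Big(\frac{|\dot q|^2}{4|q|}-|\mu|^2|q|\Big)\leq0,\qquad
\langle\sigma_v,\overline{\eta_\phi}\rangle=-\phi(v)\quad(\phi\in V).
\end{equation}
Since $Q$ annihilates $N$, the class $\sigma_v$ is orthogonal to $\overline{\eta(Q)}$. By Lemmas \ref{first} and \ref{polar} it is orthogonal to $\eta(Q)$. So it lies in $\mathcal H_W$.

The space $N$ is the full annihilator of $Q$, and $W\cap Q=0$. Hence some subspace $N_0\subset N$ is in duality with $W$. By \eqref{pairings}, the classes $\sigma_v$ with $v\in N_0$ form the required subbundle.
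\end{proof}

\subsection{Superharmonicity}
We now work in the setting of Theorem \ref{super}. In a local flat trivialization $H=\C^r\oplus\C^r$ with form $|x|^2-|y|^2$, we have $\Lambda_t=\{(K_ty,y)\}$, where $K_t$ is holomorphic and has operator norm at most one. If $|K_{t_0}y|=|y|$, then $K_ty$ is constant by the maximum principle. So the null vectors of $\Lambda$ form a flat subbundle $I$, of some rank $r-r'$. The flat bundle $H'=I^\perp/I$ has signature $(r',r')$, and $\Lambda'=\Lambda/I$ is a negative definite subbundle of it of rank $r'$.

Loops around the punctures generate $\pi_1(U)$. So the monodromy of $I$ has determinants of modulus one, and we can fix a flat norm on $\det I$. The Hermitian form gives a flat norm on $\det H$. Take local holomorphic frames $a_1,\dots,a_r$ of $A$ and $l_1,\dots,l_r$ of $\Lambda$, such that the $l_j$ with $j>r'$ are a flat frame of $I$ of volume one. Define
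\begin{equation}\label{energy}
E=E(A,\Lambda)=\frac{|a_1\wedge\dots\wedge a_r\wedge l_1\wedge\dots\wedge l_r|^2}
{\det\big(\langle a_i,a_j\rangle\big)\,\det\big(-\langle l_i,l_j\rangle\big)_{i,j\leq r'}} .
\end{equation}
It does not depend on the frames, and it is positive because $H=A\oplus\Lambda$. For a family of tori, with $A$ the Hodge bundle and $\Lambda$ spanned by a real class, $E$ is a multiple of the energy of the harmonic form in that class.

\begin{proof}[Proof of Theorem \ref{super}]
Fix $t_0$ and choose the trivialization so that $A_t=\{(x,Z_tx)\}$ with $Z_{t_0}=0$. In the same way write $\Lambda'_t\subset H'$ as the graph of a matrix $Z'_t$ with $Z'_{t_0}=0$. Dots denote derivatives at $t_0$, and the norms below are Hilbert--Schmidt norms. The numerator of \eqref{energy} is the squared modulus of a holomorphic function. In the frames given by the graphs, the two Gram matrices are $1-Z^*Z$ and $1-Z'^*Z'$. Therefore, at $t_0$,
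\begin{equation}\label{levi}
\p_t\p_{\bar t}\log E=\|\dot Z\|^2+\|\dot Z'\|^2 .
\end{equation}

For the first variation we move $A$ and $\Lambda$ separately. With $\Lambda$ held at $t_0$,
\[
E=\mathrm{const}\cdot\frac{|\det(1-Z_tK_{t_0})|^2}{\det(1-Z_t^*Z_t)}.
\]
The logarithmic derivative is $-\tr(\dot ZK_{t_0})$, and its modulus is at most $\sqrt r\,\|\dot Z\|$ by Cauchy--Schwarz. Now hold $A$ at $t_0$. The space $A_{t_0}\cap I^\perp$ maps onto a positive subspace $A'\subset H'$ of dimension $r'$. The numerator of \eqref{energy} is a constant multiple of the corresponding expression for $A'$ and $\Lambda'_t$ in $H'$. The same computation, with the sign of the form reversed, bounds this contribution by $\sqrt r\,\|\dot Z'\|$. Hence
\[
|\p_t\log E|^2\leq 2r\,\p_t\p_{\bar t}\log E .
\]
With $c=1/(2r)$ we obtain
\[
\p_t\p_{\bar t}E^{-c}=cE^{-c}\big(c\,|\p_t\log E|^2-\p_t\p_{\bar t}\log E\big)\leq0 .
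\]
A positive superharmonic function on $U$ is constant. So $E$ is constant, and \eqref{levi} gives $\dot Z=0$ at every point. Thus $A$ is flat.
\end{proof}

\section{Energy along a pencil and standard projections}\label{s3}

The aim of this section is the following result.

\begin{thm}\label{key}
Let $F:\T\to\T'$ be tight at $X$. If $Q=\im dF_X^*$ has dimension $d\geq2$ and is split, then $Q=\im d\pi_X^*$ for a standard projection $\pi$.
\end{thm}

We keep these hypotheses throughout the section.

\subsection{The determinant of the energy}
Given a pencil, attach to each $x\in X$ the number
\begin{equation}\label{ax}
a(x)=\sum_u\Big(1-\frac{2u}{e(x)}\Big),\qquad u\in\frac{k(x)}2+\mathbb Z,\quad 0<u<\frac{e(x)}2 .
\end{equation}
It vanishes when $e(x)=1$, and when $e(x)=2$ and $k(x)$ is even.

\begin{prop}\label{det}
For every pencil $(\psi_0,\psi_1)$ the following hold.
\begin{itemize}
\item[(i)] $\dim W\leq\sum_{x\in X}a(x)$.
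\item[(ii)] If $a(x)=0$ for all $x\in f^{-1}(0)$, then $\int_X|\phi|^2/|\psi_1|<\infty$ for all $\phi\in W$.
\end{itemize}
\end{prop}

\begin{proof}
We may assume $r=\dim W\geq1$. Put $q_t=\psi_1-t\psi_0$. The set $U=\{t\in\C:q_t\in Q^\circ\}$ is the complement of finitely many points $t_i$. The curves $\widehat X_{q_t}$ form an algebraic family over $U$, so the local monodromies of $\mathcal H_W$ are quasi-unipotent \cite{Schmid}. By Corollary \ref{lambda} and Theorem \ref{super}, the subbundle $\eta(W)$ is flat over $U$.

Fix a basis of $W$, and let $D(t)$ be the determinant of the Hermitian form
\[
h_t(\phi)=\int_X\frac{|\phi|^2}{|q_t|},\qquad\phi\in W .
\]
In a local flat orthonormal frame of $\eta(W)$, the sections $\eta_\phi$ have holomorphic coefficients. So $\log D$ is harmonic on $U$. Since $\psi_0\in Q^\circ$,
\begin{equation}\label{infty}
\log D(t)=-r\log|t|+O(1)\qquad(t\to\infty).
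\end{equation}

Near $t_i$ the forms $h_t$ are bounded below, because $h_t(\phi)\geq\|\phi\|^2/\|q_t\|$. By B\^ocher's theorem, $\log D+c_i\log|t-t_i|$ extends harmonically over $t_i$ for some $c_i\geq0$. Then \eqref{infty} gives
\begin{equation}\label{sumc}
\sum_ic_i=r .
\end{equation}

We now bound $c_i$. Put $\delta=t-t_i$. Outside a neighborhood of $f^{-1}(t_i)$ the integral defining $h_t$ stays bounded. At $x\in f^{-1}(t_i)$ choose a coordinate with $f-t_i=z^e$, so that $|q_t|$ is comparable to $|z|^k|z^e-\delta|$. If $\phi$ has order $j$ at $x$ and $u=j+1-k/2$, then $u>0$, and the contribution of $x$ is at most
\[
C\int_{|z|<\epsilon}\frac{|z|^{2u-2}}{|z^e-\delta|}\leq C'\,|\delta|^{-\max(0,\,1-2u/e)}\log\frac1{|\delta|}.
\]
Regard the Laurent coefficients with $0<u<e/2$ at the points of $f^{-1}(t_i)$ as linear forms on $W$, and list them in decreasing order of $1-2u/e$. Choose a basis of $W$ in echelon form for this list. Each linear form is then the first nonvanishing one for at most one basis vector. Hadamard's inequality yields
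\[
D(t)\leq C\,|\delta|^{-a_i}\Big(\log\frac1{|\delta|}\Big)^r,\qquad a_i=\sum_{f(x)=t_i}a(x).
\]
Hence $c_i\leq a_i$, and (i) follows from \eqref{sumc}.

Under the hypothesis of (ii), $D$ is bounded near $t=0$. The eigenvalues of $h_t$ are bounded below, so they are also bounded above. Fatou's lemma gives (ii).
\end{proof}

\subsection{Vanishing of the complement}

\begin{lemma}\label{dthree}
If $d\geq3$, then $W=0$.
\end{lemma}

\begin{proof}
The system $Q$ maps $X$ onto a curve $C$ which spans $\PP^{d-1}$. Let $B\subset C$ be the finite set consisting of the singular points and of the images of the ramification points, the marked points and the support of $k$. The hyperplanes tangent to $C$ at a point of $C\setminus B$ form an irreducible family of dimension $d-2$. A general tangent line of $C$ avoids $B$ and has contact of order two. So the members of this family which meet $B$, or meet $C$ somewhere with multiplicity at least three, lie in a family of dimension at most $d-3$.

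It follows that for all but finitely many $x\in X$ there is $\psi_1\in Q$ with a double zero at $x$, whose moving zeros have order at most two and avoid the support of $k$. A general $\psi_0\in Q^\circ$ completes $\psi_1$ to a pencil. Every point of $f^{-1}(0)$ has $k=0$ and $e\leq2$, hence $a=0$. By Proposition \ref{det}(ii), every $\phi\in W$ vanishes at $x$. Thus $W=0$.
\end{proof}

\begin{lemma}\label{dtwo}
If $d=2$, then $W=0$.
\end{lemma}

\begin{proof}
For fixed $k$, the sum \eqref{ax} is nondecreasing in $e$. At $e=k+2$ it equals $k/4$ for even $k$, and $\frac14\big(k+2-\frac1{k+2}\big)$ for odd $k$. By (S3) we have $e\leq k+2$ everywhere. Therefore, by \eqref{hodge},
\[
4\sum_xa(x)\leq\sum_xk(x)+2n_o=4g-4-m+2n_o=4\dim V-3m .
\]
Since $\dim W=\dim V-2$, Proposition \ref{det}(i) gives $3m\leq8$. So $m\leq2$, and $e\leq2$ everywhere. Where $e=2$, the order $k$ is even by (S3). Hence $a$ vanishes identically, and Proposition \ref{det}(i) gives $W=0$.
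\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
By the two lemmas, $Q=V$. Let $M=2K_X-\sum k(x)x$, a divisor class of degree $m$. Then
\[
g-1+\frac{m+n_o}2=d\leq h^0(M).
\]

Suppose that $M$ is nonspecial. Then $h^0(M)=m-g+1$, and the inequality becomes $\sum k(x)+n_o\leq0$. As $k\geq-1$, the function $k$ takes only the values $0$ and $-1$. So $Q=V$ consists of all differentials with at most simple poles on the set $P=\{k=-1\}$ of marked points. This is $\im d\pi_X^*$ for the map $\pi$ which forgets the marked points outside $P$.

Suppose that $M$ is special. Then $g\geq2$, and Clifford's theorem gives $h^0(M)\leq m/2+1$. It follows that $g=2$ and $n_o=0$, and so $M=K_X$ and $d=2$. The divisor $\sum k(x)x$ is then effective, even and canonical. Hence it is $2x$ for a Weierstrass point $x$, and $Q=H^0(2K_X-2x)$. These are the pullbacks of the differentials on $\PP^1$ with at most simple poles at the other five branch points. So $Q=\im d\pi_X^*$ for a standard projection onto $\T_{0,5}$.
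\end{proof}

\section{Holomorphic retracts}\label{s4}

Let $R:\T\to\T$ be a holomorphic retraction with image $Y$, and let $d=\dim Y\geq 1$. For $X\in Y$ the map $dR_X^*$ is a projection of $Q(X)$, whose kernel is the annihilator of $T_XY$. Its images $Q_X$ form a holomorphic subbundle $QY$ of rank $d$ of $T^*\T|_Y$. The rank of $R$ is at most $d$ everywhere and equals $d$ on $Y$. So $R$ is tight at every point of $Y$, with $\xi_q=q$.

\subsection{The differentials tangent to a retract}

\begin{lemma}\label{geodesic}
Let $X\in Y$ and $q\in Q(X)\setminus0$. If $q\in Q_X$, then the disk $\tau_q$ lies in $Y$. If $\tau_q$ contains a point of $Y$ other than $X$, then $q\in Q_X$.
\end{lemma}

\begin{proof}
If $q\in Q_X$, then $R\circ\tau_q=\tau_q$ by Lemma \ref{disks}. Conversely, suppose that $R$ fixes a second point of $\tau_q$. By (T3) and (T2), $R\circ\tau_q=\tau_q$, so $dR(v_q)=v_q$. Then $dR_X^*q$ has norm at most $\|q\|$ and takes the value $\|q\|$ on $v_q$. By (T2) it equals $q$.
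\end{proof}

In particular a retract of dimension one is a Teichm\"uller disk. From now on $d\geq2$.

Prescribing the orders of a differential at its zeros and at the marked points defines a stratum of $T^*\T$. The integrals of $\sqrt q$ along paths with endpoints among these points give local \emph{period coordinates} on the stratum \cite{Veech}. The group $GL_2^+(\R)$ acts on the periods through $\C=\R^2$, and it does not change the Teichm\"uller disk generated by a differential. So $QY\setminus0$ is invariant, by Lemma \ref{geodesic}. Outside a proper analytic subset, $QY$ is locally contained in one stratum. The next lemma is a known observation, usually attributed to Kontsevich; compare \cite{Moller}.

\begin{lemma}\label{linear}
Where $QY$ lies in one stratum, it is locally an open subset of a linear subspace $S$ in period coordinates. This subspace has dimension $2d$ and is defined over $\R$.
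\end{lemma}

\begin{proof}
Let $\mathcal N$ be a small connected piece of $QY$ in period coordinates, and let $S$ be its linear span. By invariance, $\bar\Pi\in T_\Pi\mathcal N$ for $\Pi\in\mathcal N$. Let $\ell_\Pi$ be a holomorphic family of linear forms vanishing on $T_\Pi\mathcal N$. The function $\ell_\Pi(\overline{\Pi'})$ is holomorphic in $\Pi$, antiholomorphic in $\Pi'$, and zero for $\Pi=\Pi'$. So it vanishes identically. Hence $\bar S\subset T_\Pi\mathcal N\subset S$, and the three spaces coincide.
\end{proof}

\begin{prop}\label{retsplit}
For $X$ outside a proper analytic subset of $Y$, the space $Q_X$ is split.
\end{prop}

\begin{proof}
(S1) Let $W$ be the set of $\phi\in V$ which annihilate $T_XY$. Since $Q_X\subset V$, we have $V=Q_X\oplus W$. For $q\in Q_X\setminus 0$ the vector $v_q$ is tangent to $Y$, by Lemma \ref{geodesic}. So $\int_X\phi\,\bar q/|q|=0$ for $\phi\in W$.

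(S2) Choose $X$ so that Lemma \ref{linear} applies on a dense open subset of $Q_X^\circ$. There, restricting $S$ to absolute periods gives a flat subbundle of $\mathcal H$ of rank at most $2d$, which is stable under conjugation. It contains the derivatives $\frac12\eta_\psi$ of $\omega_q$ in the directions $\psi\in Q_X$. So it equals $\mathcal H_{Q_X}$. By continuity, $\mathcal H_{Q_X}$ is flat on all of $Q_X^\circ$.

(S3) Let $d=2$. We count vanishing periods, in the manner of \cite{MW}. For $X$ outside a proper analytic subset, the marked points and the points with $(k,e)\neq(0,1)$ move holomorphically as $X'$ varies near $X$. They keep their values of $k$ and $e$, and the coincidences among them and among their images under $f$ do not change.

Suppose that $e$ does not divide $k+2$ at one of these points $x$. Then $e\geq2$. Choose a local holomorphic frame $\psi_0,\psi_1$ of $QY$ with $\psi_0\in Q_{X'}^\circ$ and $\ord_x\psi_1=k+e$. The differentials $c\,\psi_1(X')$, with $c$ near $1$, form a submanifold $\mathcal Z$ of dimension three of one stratum. Consider
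\[
q=c\,(\psi_1-\delta\psi_0),
\]
with $\delta$ in a small open sector with vertex $0$. These differentials fill a simply connected open subset of $QY$ inside another stratum. By Lemma \ref{linear} their period vectors lie in a fixed subspace $S$ of dimension four, defined over $\R$.

Near $x$ take a coordinate with $f=z^e$, and put $z=\delta^{1/e}\zeta$. As $\delta\to0$, a scalar multiple of $q$ converges to $\zeta^k(\zeta^e-1)\,d\zeta^2$. Let $\rho=\exp(2\pi\sqrt{-1}/e)$. We choose two paths $\gamma_1,\gamma_2$ between zeros or marked points of $q$.
\begin{itemize}
\item If $k\neq0$, take the segments from $\zeta=0$ to $1$ and from $0$ to $\rho$. The ratio of their periods tends to $\pm\exp(\pi\sqrt{-1}(k+2)/e)$.
\item If $k=0$, then $e\geq3$. Take the paths through the origin from $1$ to $\rho$ and from $\rho$ to $\rho^2$. The ratio of their periods tends to $\pm\rho$.
\end{itemize}
In both cases the limit is not real. Since $S$ is defined over $\R$, the periods along $\gamma_1$ and $\gamma_2$ are independent linear forms on $S$.

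As $\delta\to0$, the period vector of $q$ converges, and these two forms tend to zero. So the limit lies in a fixed plane of $S$. Every zero of $c\,\psi_1$ is a limit of zeros of $q$. Hence the period coordinates of $c\,\psi_1$ are fixed linear functions of this limit. This gives $\dim\mathcal Z\leq2$, a contradiction.
\end{proof}

\subsection{The classification}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{retsplit} and Theorem \ref{key}, there are $X\in Y$ and a standard projection $\pi:\T\to\T''$ with $Q_X=\im d\pi_X^*$. By Lemma \ref{geodesic} and (T2), the map $q\mapsto\tau_q(\|q\|)$ is a bijection from the open unit ball of $Q_X$ onto $Y$. By Lemma \ref{disks}, $\pi$ carries it to the corresponding parametrization of $\T''$ centered at $\pi(X)$. So $\pi|_Y$ is a holomorphic bijection onto $\T''$, and $Y$ is the image of a holomorphic section of $\pi$.

If $\pi$ is a composition $\T_{2,n}\to\T_{0,6}\to\T_{0,5}$, we obtain a section of $\T_{0,6}\to\T_{0,5}$. This contradicts Theorem \ref{sections}. So $\pi$ is a forgetful map $\T_{g,n}\to\T_{g,l}$, and $l<n$ because $Y\neq\T$. Each forgotten point defines a section of $\T_{g,l+1}\to\T_{g,l}$. By Theorem \ref{sections}, $(g,l)$ is $(2,0)$ or $(1,2)$, and the forgotten points are fixed points of the involution. They are distinct, so $n\leq6$.

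Conversely, if $s$ is a Weierstrass section of $\pi$, then $s\circ\pi$ is a holomorphic retraction onto its image.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cover}]
A holomorphic left inverse would make the image of $\T(S)$ a proper retract of dimension at least three. As $\widetilde S$ has genus at least three, Theorem \ref{main} excludes this.
\end{proof}

\begin{proof}[Proof of Corollary \ref{iterate}]
Suppose that $F$ has a fixed point. The Kobayashi metric of $\T$ is complete, so the theorem of Bedford and Abate applies \cite{Bedford}, \cite[Chapter 2.1]{Abate}. It says that a subsequence of the iterates of $F$ converges to a holomorphic retraction, and that $F$ restricts to an automorphism of its image $Y$. Moreover, $\dim Y$ is the number of eigenvalues of modulus one of $dF$ at any fixed point.

Since $F$ is not an automorphism, $Y\neq\T$. By Theorem \ref{main}, $Y$ is a point or a Teichm\"uller disk. All fixed points of $F$ lie in $Y$, and an automorphism of a disk with two fixed points is the identity.
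\end{proof}

\section{Isometric submersions}\label{s5}

Let $F:\T\to\T'$ be an isometric submersion at $X$, where $\T'=\T_{g',n'}$ has dimension at least two. Put $X'=F(X)$. Then $L=dF_X^*:Q(X')\to Q(X)$ is an isometric embedding, and $F$ is tight at $X$. Using the isomorphisms $\T_{2,0}\cong\T_{0,6}$ and $\T_{1,2}\cong\T_{0,5}$, we may assume that $2g'+n'\geq5$.

The following lemma is due to Gekhtman and Greenfield \cite{GG}, who adapt an argument of Markovi\'c \cite{Markovic0}. We recall the short proof.

\begin{lemma}\label{rudin}
There is a nonconstant holomorphic map $h:X\to X'$ with $\im L=h^*Q(X')$.
\end{lemma}

\begin{proof}
Let $\xi_1,\dots,\xi_d$ be a basis of $Q(X')$. It defines a map $\Phi':X'\to\PP^{d-1}$, which is an embedding because $4g'-4+n'\geq2g'+1$. The differentials $L\xi_j$ define a map $\Phi:X\to\PP^{d-1}$.

Rudin's theorem \cite{Rudin} states that two tuples $(u_j)$ of integrable functions on finite measure spaces have the same distribution if the integrals $\int|1+\sum z_ju_j|$ agree for all complex $z_j$. Apply it to the ratios $\xi_j/\xi_1$ and $L\xi_j/L\xi_1$. This gives $\Phi_*|L\xi_1|=\Phi'_*|\xi_1|$. So $h=\Phi'^{-1}\circ\Phi$ is defined, and $L\xi=u\,h^*\xi$ for a meromorphic function $u$ independent of $\xi$. The equality of measures says that $\sum_{h(x)=y}|u(x)|=1$ for general $y$. Hence $u$ is bounded, and so it is constant.
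\end{proof}

\begin{lemma}\label{covsplit}
The space $Q=h^*Q(X')$ is split.
\end{lemma}

\begin{proof}
A general $\xi\in Q(X')$ has simple zeros, and simple poles at all the marked points. The space $V$ associated with the full system $Q(X')$ is therefore $Q(X')$ itself.

For $\phi\in V$ on $X$, the trace $h_*\phi$ satisfies $\int_{X'}|h_*\phi|^2/|\xi|<\infty$ by Cauchy--Schwarz, so it lies in $Q(X')$. Thus $V=Q\oplus W$ with $W=V\cap\ker h_*$. For $q=h^*\xi$,
\[
\int_X\phi\,\frac{\bar q}{|q|}=\int_{X'}h_*\phi\,\frac{\bar\xi}{|\xi|},
\]
which gives (S1). The bundle $\mathcal H_Q$ is the pullback of the whole anti-invariant cohomology of the double covers $\widehat X'_\xi$, which gives (S2).

If $d=2$, then $X'$ is a sphere with five marked points, and we may identify $f$ with $h$. For general $\xi$ we have $k(x)+2=e(x)\,(\ord_{h(x)}\xi+2)$, which gives (S3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{subm}]
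(i) By Lemmas \ref{rudin} and \ref{covsplit} and Theorem \ref{key}, $\im dF_X^*=\im d\pi_X^*$ for a standard projection $\pi$. Taking annihilators gives the first statement. If $n=0$ and $g\geq3$, then $\pi$ is the identity, so $dF_X^*$ is an isometric isomorphism. By Lemma \ref{disks} and (T2), $F$ is bijective, hence biholomorphic.

(ii) For each standard projection $\pi$, the set where $\ker dF=\ker d\pi$ is analytic. By (i), these finitely many sets cover $\T$, so one of them is $\T$. The corresponding $\pi$ is a submersion with connected fibers. Hence $F=G\circ\pi$ with $G$ holomorphic. The coderivative of $G$ is an isometric isomorphism, so $G$ is biholomorphic, as in (i).
\end{proof}

\end{document}
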